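\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\scl}{sc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\diff}{\mathrm{diff}^1(\mathbb{R})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On self-similar measures and normal numbers in real bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\{f_i(x)=s_ix+t_i\}$ be a self-similar IFS on $\R$ with fixed points $x_i$, let $\mu$ be a non-atomic self-similar measure, let $g$ be a $C^1$ diffeomorphism, and let $\beta>1$ be any real number. We prove that for $\mu$-almost every $x$ the number $g(x)$ is normal in base $\beta$, unless all the $|s_i|$ are rational powers of $\beta$ and all the numbers $s_i$ and $g'(x)(x_i-x_j)$ lie in $\Q(\beta)$. In particular, the Pisot assumption can be removed from a theorem of Algom, Baker and Shmerkin. We also remove it from the equidistribution criterion of Hochman and Shmerkin.
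\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}
For a real number $\beta>1$, consider the map
$$T_\beta(x)=\beta x \bmod 1,\qquad x\in\R .$$
It has exactly one absolutely continuous invariant probability measure, the \emph{Parry measure} \cite{Renyi,Parry}. A number $x$ is \emph{$\beta$-normal} if its $T_\beta$-orbit equidistributes for this measure. For integer $\beta$ this is normality in the sense of Borel. A measure is \emph{pointwise $\beta$-normal} if it gives full mass to the $\beta$-normal numbers. Lebesgue measure has this property, and one expects a dynamically defined measure to have it too, unless the measure is arithmetically tied to $\beta$. In this paper we confirm this for self-similar measures, in every real base.

A \emph{self-similar IFS} is a finite family of maps $f_i(x)=s_ix+t_i$, $i\in\mathcal A$, with $0<|s_i|<1$ and $t_i\in\R$. We write $x_i=t_i/(1-s_i)$ for the fixed point of $f_i$. Each strictly positive probability vector $(p_i)$ determines a \emph{self-similar measure}, the unique probability measure with
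$$\mu=\sum_{i\in\mathcal A}p_i\cdot f_i\mu ,$$
where $f\mu$ denotes the push-forward. It is non-atomic exactly when the $x_i$ are not all equal. We write $a\sim b$ if $\log|a|/\log|b|\in\Q$, and $\diff$ for the set of $C^1$ diffeomorphisms of $\R$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\beta>1$ be any real number, let $\mu$ be a non-atomic self-similar measure for the IFS $\{f_i(x)=s_ix+t_i\}$, and let $g\in\diff$. Then for $\mu$-almost every $x$ the number $g(x)$ is $\beta$-normal, unless both of the following hold:
\begin{enumerate}
\item[(a)] $s_i\sim\beta$ and $s_i\in\Q(\beta)$ for all $i$;
\item[(b)] $g'(x)(x_i-x_j)\in\Q(\beta)$ for all $i,j$.
\end{enumerate}
In particular, if $s_i\not\sim\beta$ for some $i$, then $g\mu$ is pointwise $\beta$-normal for every $g\in\diff$.
\end{theorem}

The IFS may have arbitrary overlaps. As an example, almost every point of the middle-thirds Cantor set is normal in the bases $3/2$, $e$ and $\pi$. Since $\Q(\beta)$ is countable, the theorem has two further consequences. First, for a given $\beta$ there are, up to translation, only countably many IFSs that carry a non-atomic self-similar measure which is not pointwise $\beta$-normal. Second, if the level sets of $g'$ are $\mu$-null, as happens when $g$ is strictly convex, then $g\mu$ is pointwise $\beta$-normal for every $\beta>1$.

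Recall that a \emph{Pisot number} is an algebraic integer $\beta>1$ whose other conjugates lie in the open unit disc. For such bases, which include the integers, the exception in Theorem \ref{thm:main} is the right one.

\begin{theorem}\label{thm:converse}
Let $\beta$ be a Pisot number, let $\mu$ be a non-atomic self-similar measure that is singular with respect to Lebesgue measure, and let $c\neq0$. Suppose that \textup{(a)} holds and that $c(x_i-x_j)\in\Q(\beta)$ for all $i,j$. Then there is $y\in\R$ such that, for $\mu$-almost every $x$, the number $cx+y$ is not $\beta$-normal.
\end{theorem}

Thus, for Pisot $\beta$ and singular $\mu$, all translates of $\mu$ are pointwise $\beta$-normal if and only if (a) or (b) fails, with $g'=1$. For other bases we do not obtain a full classification. The exceptional case contains non-normal measures for every $\beta$, but Theorem \ref{thm:converse} is false for transcendental $\beta$; see Remark \ref{rem:examples}.

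The subject goes back to Cassels \cite{Cassels} and Schmidt \cite{Schmidt}, who treated the Cantor--Lebesgue measure in integer bases. Host \cite{Host} proved an analogue for invariant measures. Hochman and Shmerkin \cite[Theorem 1.2]{HS} found a criterion for pointwise normality in Pisot bases in terms of the scenery flow, and applied it to IFSs satisfying a separation condition. Algom, Baker and Shmerkin \cite[Theorem 1.1]{ABS} dispensed with separation. Their theorem is the last sentence of Theorem \ref{thm:main} for Pisot $\beta$. B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu \cite{BKPW} extended it to self-conformal measures, again in Pisot bases. Whether the Pisot assumption is needed was left open in \cite{HS}, and for self-similar measures it is posed as a problem in Algom's survey \cite[Section 4.2]{Algom}. Related partial results for non-Pisot bases are due to Fishbein \cite{Fishbein}.

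When $s_i\sim\beta$ for all $i$, normality can still be caused by the translations or by $g$. For integer $\beta$, Dayan, Ganguly and Weiss \cite{DGW} proved it under an irrationality condition on the translations, when the $s_i$ are integer powers of $\beta$. Also for integer $\beta$, Algom, Rodriguez Hertz and Wang \cite{ARW} proved it whenever the Fourier transform of $\mu$ tends to zero. Non-affine analytic images of separated self-similar measures were treated in Pisot bases in \cite[Theorem 1.7]{HS}.

Theorem \ref{thm:main} therefore improves on \cite{ABS} in two ways. The base is arbitrary, and the dependent case is covered, for all $C^1$ images, outside an explicit countable family. The earlier methods do not reach general $\beta$. The proof in \cite{HS} uses the Pisot property to control convolutions of $T_\beta$-invariant measures, while \cite{ARW,DGW} use that $T_\beta$ is an endomorphism of the circle. Moreover, Fourier decay does not imply $\beta$-normality in general \cite[Section 4.2]{Algom}.

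We end this section with an informal account of the proof, which has three steps. In the first we prove the Hochman--Shmerkin criterion for all $\beta$. As in \cite{HS}, a limit $\nu$ of the empirical measures of a typical orbit is built from magnified pieces of $\mu$. Under the spectral hypothesis of the criterion, each piece appears at a uniformly random scale. The new observation is that this scale is invariant under the dynamics, so $n$ digits of a point carry only $o(n)$ information about it. The scale then supplies $n\log\beta-o(n)$ entropy to the digits of a second point of the same piece, and so $\nu$ has maximal entropy. This is close in spirit to the use of zero entropy in Wu's proof of Furstenberg's intersection conjecture \cite{Wu}.

In the second step we treat random series in powers of $\beta$ whose coefficient lies outside $\Q(\beta)$. Changing a block of the random digits moves the orbit by a non-zero amount. We show that a fixed proportion of the blocks can be paired so that this amount has one common, very small, order of magnitude. The dynamics expands it, and martingale convergence turns it into a form of translation invariance. This follows the exponential drift scheme of Benoist and Quint \cite{BQ}; compare also \cite{DGW}. The pairing relies on an idea from the recent proof of the exact overlaps conjecture \cite{OpenAI}; see also \cite{KK}.

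In the third step we disintegrate $\mu$ into measures to which the first two steps apply.

\subsection{Statement of the main steps in the proof}\label{sec:steps}
A \emph{limit measure} of $x\in\R$ is a weak accumulation point of $\frac1N\sum_{n=1}^N\delta_{T_\beta^nx}$ in $\mathcal P([0,1])$, where $\mathcal P(\cdot)$ denotes the space of Borel probability measures. So $x$ is $\beta$-normal if and only if its only limit measure is the Parry measure.

We use the terminology of \cite{HS} for the scenery flow. Balls are closed. For $\mu\in\mathcal P(\R)$, $x\in\supp\mu$ and $t\geq0$, let $\mu_{x,t}$ be the image of the normalized restriction of $\mu$ to $B(x,e^{-t})$ under $y\mapsto e^t(y-x)$. The maps $S_t\eta=\eta_{0,t}$ form a semiflow $S$ on
$$\mathcal M^\square=\{\eta\in\mathcal P([-1,1]):0\in\supp\eta\}.$$
Probability measures on $\mathcal P([-1,1])$ are called distributions. The measure $\mu$ \emph{generates} the distribution $P$ if, for $\mu$-almost every $x$,
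$$\frac1N\int_0^N\delta_{\mu_{x,t}}\,dt\longrightarrow P\qquad(N\to\infty).$$
In that case $P$ is carried by $\mathcal M^\square$ and is $S$-invariant \cite[Theorem 1.7]{Hochman}. It is \emph{trivial} if it is concentrated on $\delta_0$. Write $e(s)=\exp(2\pi is)$. The \emph{pure point spectrum} $\Sigma(P,S)$ is the set of $\alpha\in\R$ for which some non-zero $\varphi\in L^2(P)$ satisfies $\varphi\circ S_t=e(\alpha t)\varphi$ for all $t\geq0$.

The first step is the following theorem. For Pisot $\beta$, part (2) is \cite[Theorem 1.2]{HS}.

\begin{theorem}\label{thm:criterion}
Let $\beta>1$, let $\mu\in\mathcal P(\R)$ generate a non-trivial $S$-ergodic distribution $P$, and let $g\in\diff$.
\begin{enumerate}
\item For $\mu$-almost every $x$, every limit measure $\nu$ of $g(x)$ satisfies $\nu(\{0\})=0$.
\item If $k/\log\beta\notin\Sigma(P,S)$ for every integer $k\ne0$, then $g\mu$ is pointwise $\beta$-normal.
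\end{enumerate}
\end{theorem}

It is proved in Section \ref{sec:criterion}.

For the second step, call a sequence $a\in\{0,1\}^\N$ \emph{admissible} if $\beta^{m-n}\geq2$ whenever $m>n$ and $a_m=a_n=1$, and if
\begin{equation}\label{eq:gaps}
\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\#\{n\leq N:a_{n+1}=\dots=a_{n+R}=0\}=0 .
\end{equation}
Let $E_\beta$ be the set of $c\in\R$ such that $c\,p(\beta)\in\Z[\beta,\beta^{-1}]$ for some polynomial $p$ with coefficients in $\{-1,0,1\}$ and $p(\beta)\neq0$. Note that $E_\beta\subseteq\Q(\beta)$.

\begin{theorem}\label{thm:series}
Let $\beta>1$, let $a$ be admissible, and let $g\in\diff$. Put $X=\sum_{n\geq1}\varepsilon_na_n\beta^{-n}$, where the $\varepsilon_n$ are independent and uniform on $\{0,1\}$. Then almost surely the following holds: if $g'(X)\notin E_\beta$, then every limit measure $\nu$ of $g(X)$ with $\nu(\{0\})=0$ is the Parry measure.
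\end{theorem}

This is proved in Section \ref{sec:series}. The third step, the deduction of Theorem \ref{thm:main}, is carried out in Section \ref{sec:main}, where we also prove Theorem \ref{thm:converse}.

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

\subsection{Preliminaries}
From now on $T=T_\beta$. The digits of $x\in\R$ are $z_n(x)=\lfloor\beta T^{n-1}x\rfloor$, $n\geq1$. They lie in $\{0,\dots,\lfloor\beta\rfloor\}$ for $n\geq2$, and
\begin{equation}\label{eq:digits}
T^nx=\beta^nx-\sum_{j=1}^nz_j(x)\beta^{n-j}.
\end{equation}
Let $I_n(x)$ be the set of points with the same first $n$ digits as $x$. It is an interval of length at most $\beta^{-n}$. It may be much shorter, but there is a useful one-sided bound. Since $T^jx\geq\beta^{j-n}T^nx$ for $1\leq j\leq n$, we have
\begin{equation}\label{eq:left}
0\leq u\leq T^nx\quad\Longrightarrow\quad x-\beta^{-n}u\in I_n(x)\ \text{ and }\ T^n(x-\beta^{-n}u)=T^nx-u .
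\end{equation}

The $\beta$-shift $\Omega_\beta$ is the closure of the set of digit sequences of points of $[0,1)$. We denote the shift by $\sigma$, and define $\pi:\Omega_\beta\to[0,1]$ by $\pi(z)=\sum z_n\beta^{-n}$. The $\beta$-shift has topological entropy $\log\beta$. It has a unique measure of maximal entropy, which $\pi$ maps to the Parry measure \cite{Hofbauer}.

We need two facts about a measure $\mu$ that generates a distribution $P$. First, for $g\in\diff$ the measure $g\mu$ generates either $P$ or its image under the reflection of $[-1,1]$ \cite[Proposition 1.9]{Hochman}. Reflection commutes with $S$, so it suffices to prove Theorem \ref{thm:criterion} when $g$ is the identity. Second, $P$ is quasi-Palm \cite[Theorem 1.7]{Hochman}. We use this only in the following form: if $P(\mathcal E)=1$, then for $P$-almost every $\eta$ and $\eta$-almost every $u\in(-1,1)$ we have $\eta_{u,t}\in\mathcal E$ for some $t$.

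\begin{Lemma}\label{lem:P}
Let $P$ be as in Theorem \ref{thm:criterion}. Then $P$-almost every $\eta$ satisfies $\eta(\{0\})=0$ and $\eta((-r,0))>0$ for all $r>0$. Each $S_t$ is continuous at $P$-almost every point.
\end{Lemma}

\begin{proof}
The conditions ``$\eta(\{0\})>0$'' and ``$\eta((-r,0))=0$ for some $r>0$'' define $S$-invariant sets, so each has measure $0$ or $1$. If the first has measure $1$, then $S_t\eta(\{0\})\to1$ almost surely, and invariance forces $P$ to be trivial. So it has measure $0$.

Suppose the second has measure $1$. By the quasi-Palm property, for $P$-almost every $\eta$, $\eta$-almost every $u\in(-1,1)$ satisfies $\eta(\{u\})=0$ and $\eta((u-r,u))=0$ for some $r>0$. Only countably many points of $\supp\eta$ have the latter property. Hence $\eta((-1,1))=0$, which contradicts $0\in\supp\eta$.

Finally, $S_t$ is continuous at $\eta\in\mathcal M^\square$ if $\eta(\{\pm e^{-t}\})=0$. By invariance, the probability that this fails is the same for all $t>0$, and by Fubini's theorem it is zero.
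\end{proof}

\subsection{No atom at the origin}
We prove part (1). The idea is that long runs of zeros are cheap to describe, but have very small conditional $\mu$-measure.

Call $n$ a \emph{$k$-good time} for $x$ if
$$\mu\big(B(x,\beta^{-n-k})\big)\leq\tfrac12\,\mu\big([x-\beta^{-n},x]\big).$$
The set $\mathcal U_k=\{\eta:\eta(B(0,\beta^{1-k}))<\frac12\eta((-1,0))\}$ is open, and $P(\mathcal U_k)\to1$ by Lemma \ref{lem:P}. If $\mu_{x,s\log\beta}\in\mathcal U_k$ for some $s\in[n,n+1]$, then $n$ is $k$-good. So for almost every $x$, the upper density of the times that are not $k$-good tends to $0$ as $k\to\infty$.

An \emph{$(m,N)$-pattern} is a family of disjoint integer intervals $[n_i,n_i+\ell_i]\subseteq[2,N]$ with $\ell_i\geq m$, together with digits $d_i\in\{1,\dots,\lfloor\beta\rfloor\}$. A pattern has at most $N/m$ intervals. Hence there are at most $e^{\epsilon_mN}$ patterns for large $N$, where $0<\epsilon_m\to0$ as $m\to\infty$. We say that $x$ \emph{follows} the pattern if $z_{n_i}(x)=d_i$ and $z_{n_i+1}(x)=\dots=z_{n_i+\ell_i}(x)=0$ for all $i$. In that case put
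$$F(x)=\prod_i\frac{\mu(I_{n_i+\ell_i}(x))}{\mu(I_{n_i-1}(x))}.$$
Given the first $n_i-1$ digits, the $i$-th factor is the conditional probability of the $i$-th prescribed block. Integrating out the blocks from last to first shows that the integral of $1/F$ over the points following the pattern is at most $1$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $x$, every $m$ and all large $N$,
\begin{equation}\label{eq:pattern}
F(x)\geq e^{-2\epsilon_mN}\quad\text{for every $(m,N)$-pattern that $x$ follows.}
\end{equation}

Fix a typical $x$. As $P$ is non-trivial, $\mu$ has no atoms, so we may assume that $x$ has infinitely many non-zero digits. Suppose that a limit measure $\nu$ of $x$ has $\nu(\{0\})=\theta>0$, and let $N\to\infty$ along a sequence that defines $\nu$. Choose $k$ so that the times that are not $k$-good have upper density less than $\theta/4$, and let $m\geq8k/\theta$.

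Take the pattern formed by the maximal runs of at least $m$ zeros in $z_2(x)\dots z_N(x)$, each with the non-zero digit that precedes it; an initial run is ignored. If $T^nx<\beta^{-m}$, then $z_{n+1}(x)=\dots=z_{n+m}(x)=0$. Hence $\sum\ell_i\geq(\theta-o(1))N$. If $G_i$ is the number of $k$-good times in $[n_i,n_i+\ell_i-k]$, it follows that $\sum G_i\geq\theta N/2$ for large $N$.

Since $d_i\neq0$, we have $T^{n_i-1}x\geq1/\beta$. So $I_{n_i-1}(x)\supseteq[x-\beta^{-n_i},x]$ by \eqref{eq:left}, while $I_{n_i+\ell_i}(x)\subseteq B(x,\beta^{-n_i-\ell_i})$. Among the $G_i$ good times we can choose at least $G_i/k$ that are at mutual distance at least $k$. Chaining their defining inequalities shows that the $i$-th factor of $F(x)$ is at most $2^{-G_i/k}$. Thus $F(x)\leq2^{-\theta N/(2k)}$, which contradicts \eqref{eq:pattern} when $m$ is large. This proves part (1).

\subsection{Joining the orbit with the scenery}
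Assume now the spectral hypothesis of part (2). Let $\zeta_n$ be the image under $T^n$ of the normalized restriction of $\mu$ to $I_n(x)$. For almost every $x$,
\begin{equation}\label{eq:martingale}
\frac1N\sum_{n=1}^N\Big(f(T^nx)-\int f\,d\zeta_n\Big)\longrightarrow0\qquad\text{for all }f\in C([0,1]).
\end{equation}
This is the martingale argument of \cite[Section 2]{HS}. Indeed, $f(T^nx)$ is uniformly approximated by a function of $z_{n+1}(x),\dots,z_{n+k}(x)$. For such a function, the summands along each residue class modulo $k$ are bounded martingale differences, and so obey the law of large numbers.

Fix a typical $x$, with digit sequence $z(x)$, and a limit measure $\nu$ of $x$. We must show that $\nu$ is the Parry measure. Along a subsequence of a sequence defining $\nu$, the measures
$$\frac1N\sum_{n=1}^N\int_0^1\delta_{(\sigma^nz(x),\ t,\ \mu_{x,(n-t)\log\beta},\ \zeta_n)}\,dt$$
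converge on the compact space $\Omega_\beta\times[0,1]\times\mathcal P([-1,1])\times\mathcal P([0,1])$. Let $(z,t,\eta,\zeta)$ be a random variable with the limit law, and put $Z=\pi(z)$. Then $Z$ has law $\nu$, $t$ is uniform, $\eta$ has law $P$, and $\E\zeta=\nu$ by \eqref{eq:martingale}. Given $(z,t,\eta,\zeta)$, draw a point $u$ with law $\eta$, and put
$$Z'=Z+\beta^tu .$$

\begin{Claim}\label{claim:joining}
The following hold.
\begin{enumerate}
\item The triples $(z,t,\eta)$ and $(\sigma z,t,S_{\log\beta}\eta)$ have the same law.
\item The variables $t$ and $\eta$ are independent.
\item The measure $\nu$ is absolutely continuous with respect to the law of $Z'$.
\end{enumerate}
\end{Claim}

\begin{proof}
(1) The map in question takes the $n$-th term of the average to the next one, and it is continuous almost everywhere for the limit law by Lemma \ref{lem:P}.

(2) Write $S^r=S_{r\log\beta}$. The law of $(t\bmod1,\eta)$ is a limit of the measures
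$$\frac1N\int_0^N\delta_{(-s\bmod1,\ \mu_{x,s\log\beta})}\,ds .$$
As in (1), it is invariant under $(t,\eta)\mapsto(t-r,S^r\eta)$ for every $r\geq0$. For an integer $k\neq0$, put $\varphi(\eta)=\E(e(kt)\mid\eta)$. Invariance gives
$$\varphi(S^r\eta)=\E\big(e(k(t-r))\mid S^r\eta\big)=e(-kr)\,\E\big(\varphi(\eta)\mid S^r\eta\big).$$
The variables $\varphi(S^r\eta)$ and $\varphi(\eta)$ have the same $L^2$ norm, so the last conditional expectation equals $\varphi(\eta)$. Thus $\varphi\circ S^r=e(-kr)\varphi$. As $-k/\log\beta\notin\Sigma(P,S)$, we get $\varphi=0$. Hence $t$ is uniform conditionally on $\eta$.

(3) Let $\eta^*$ be the image of $\eta$ under $v\mapsto Z+\beta^tv$. We claim that almost surely
\begin{equation}\label{eq:dominate}
\eta\big((-\beta^{-t}Z,0)\big)\cdot\zeta\leq\eta^* .
\end{equation}
This is a closed condition on $(z,t,\eta,\zeta)$, because the scalar on the left is lower semicontinuous. So it suffices to check it for the quadruples in the average. Put $B=B(x,\beta^{t-n})\supseteq I_n(x)$. For the $n$-th quadruple, $\eta^*$ is the image of $\mu|_B/\mu(B)$ under the affine map that agrees with $T^n$ on $I_n(x)$. Hence $\eta^*\geq\frac{\mu(I_n(x))}{\mu(B)}\zeta_n$. The scalar in \eqref{eq:dominate} equals $\mu((x-\beta^{-n}T^nx,x))/\mu(B)$, which is at most $\mu(I_n(x))/\mu(B)$ by \eqref{eq:left}. This proves \eqref{eq:dominate}.

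By part (1) of the theorem, $Z>0$ almost surely. So the scalar in \eqref{eq:dominate} is positive by Lemma \ref{lem:P}, and $\zeta\ll\eta^*$ almost surely. Therefore $\nu=\E\zeta\ll\E\eta^*$, and $\E\eta^*$ is the law of $Z'$.
\end{proof}

\subsection{The entropy argument}
Write $z_1^n=(z_1,\dots,z_n)$. We denote Shannon entropy by $H$ and mutual information by $I(\cdot\,;\cdot)$, using natural logarithms.

\begin{Claim}\label{claim:information}
We have $I\big(t\,;(z_1^n,\eta,u)\big)=o(n)$.
\end{Claim}

\begin{proof}
The variables $t$ and $\eta$ are independent, and $u$ is independent of $(z,t)$ given $\eta$. By the chain rule, the quantity in question equals $H(z_1^n\mid\eta)-H(z_1^n\mid\eta,t)$. Let $t_k=\lfloor2^kt\rfloor$. Cut $z_1^n$ into blocks of length $m$. Since $S_{jm\log\beta}\eta$ is a function of $\eta$, Claim \ref{claim:joining}(1) gives
$$H(z_1^n\mid\eta)\leq H(t_k)+H(z_1^n\mid\eta,t_k)\leq H(t_k)+\lceil n/m\rceil\,H(z_1^m\mid\eta,t_k).$$
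Letting $n\to\infty$ and then $k\to\infty$, we obtain
$$\limsup_{n\to\infty}\frac1nH(z_1^n\mid\eta)\leq\frac1mH(z_1^m\mid\eta,t)\qquad\text{for every }m .$$
The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(2)]
Suppose that $\nu$ is not the Parry measure. Then the stationary process $z$ has entropy less than $\log\beta$. By the Shannon--McMillan--Breiman theorem for stationary processes, there are $\alpha<1$ and $\theta>0$ such that, for all large $n$, some set of at most $\beta^{\alpha n}$ words contains $z_1^n$ with probability at least $\theta$. Hence there is a union $E_n$ of at most $\beta^{\alpha n}$ intervals of length $\beta^{-n}$ with $\nu(E_n)\geq\theta$. By Claim \ref{claim:joining}(3), and since $u\neq0$ almost surely, there are $\theta',r>0$ with
$$\PP(Z'\in E_n,\ |u|\geq r)\geq\theta'\qquad\text{for all large }n .$$
So the event
$$\mathcal E_n=\Big\{|u|\geq r,\ \ \dist\Big(\sum_{j\leq n}z_j\beta^{-j}+\beta^tu,\ E_n\Big)\leq\beta^{-n}\Big\}$$
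has probability at least $\theta'$.

On the other hand, for fixed $(z_1^n,\eta,u)$, the set of $t\in[0,1]$ for which $\mathcal E_n$ holds has Lebesgue measure at most $3\beta^{(\alpha-1)n}/(r\log\beta)$. This bounds the measure of $\mathcal E_n$ under the product of the laws of $t$ and $(z_1^n,\eta,u)$. Mutual information is the relative entropy of the joint law with respect to this product, and relative entropy does not increase on passing to the partition $\{\mathcal E_n,\mathcal E_n^c\}$. Therefore
$$I\big(t\,;(z_1^n,\eta,u)\big)\geq\theta'(1-\alpha)\,n\log\beta-O(1).$$
This contradicts Claim \ref{claim:information}.
\end{proof}

\section{Proof of Theorem \ref{thm:series}}\label{sec:series}

\subsection{Pairs at a fixed scale}
For a non-zero $v\in\R^k$ put $\scl(v)=\lfloor\log_2\|v\|_\infty\rfloor$. We start with a form of Kraft's inequality.

\begin{Lemma}\label{lem:kraft}
Let $F\subset\R^k$ be finite. For $\tau\in F$, let $N_F(\tau)$ be the number of distinct values of $\scl(\tau-\tau')$ with $\tau'\in F\setminus\{\tau\}$. Then every $F$-valued random variable $\tau$ satisfies $H(\tau)\leq k\log4\cdot\E N_F(\tau)$.
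\end{Lemma}

\begin{proof}
By Gibbs' inequality it suffices to show that $\sum_{\tau\in F}4^{-kN_F(\tau)}\leq1$. We use induction on $|F|$, the case $|F|=1$ being clear. Suppose that the diameter of $F$ lies in $[2^\ell,2^{\ell+1})$. Split $F$ into at most $4^k$ sets $F'$ of diameter less than $2^{\ell-1}$. Every $\tau\in F$ is at distance at least $2^{\ell-1}$ from some point of $F$. So $N_F(\tau)\geq N_{F'}(\tau)+1$ for $\tau\in F'$, and the induction hypothesis for the sets $F'$ gives the result.
\end{proof}

For each finite $A\subset\R$ and each $\ell\in\Z$, fix a maximal family of disjoint pairs $\{v,v'\}\subseteq A$ with $\scl(v-v')=\ell$. We call its members the \emph{$\ell$-pairs} of $A$. Let $B_A(v)$ be the set of $\ell$ for which $v$ belongs to an $\ell$-pair. By maximality,
\begin{equation}\label{eq:maximal}
\scl(v-v')\in B_A(v)\cup B_A(v')\qquad\text{for all distinct }v,v'\in A .
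\end{equation}

\begin{Lemma}\label{lem:pairs}
For all $c_0>0$ and $b\in\N$ there is $\kappa>0$ with the following property. Let $\lambda_1,\dots,\lambda_D$ be real numbers, and let
$$\Lambda=\Big\{\sum_{i=1}^Dn_i\lambda_i:\ n_i\in\Z,\ |n_i|\leq b\Big\}.$$
Let $A$ be a random non-empty subset of $\Lambda$ with $\E\log|A|\geq c_0D$, and given $A$ let $W$ be uniform on $A$. Then $\PP(\ell\in B_A(W))\geq\kappa$ for at least $\kappa D$ integers $\ell$.
\end{Lemma}

The first step of the proof is a variant of \cite[Lemma 3.2]{OpenAI}, and rests on the same idea of recovering several independent copies of $W$ from their sum. The second step shows that the pairs cannot be spread thinly over many scales, which is essential for our application.

\begin{proof}
Put $m_\ell=\PP(\ell\in B_A(W))$ and $s=\sum_\ell m_\ell$; only finitely many terms are non-zero. For an integer $k\geq2$, let $(A_i,W_i)$, $1\leq i\leq k$, be independent copies of $(A,W)$. Write $\mathbf A=(A_1,\dots,A_k)$, $\tau=(W_1,\dots,W_k)$ and $V=W_1+\dots+W_k$. Counting the possible values of $V$ gives
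\begin{equation}\label{eq:sumset}
H(V)\leq D\log(2kb+1).
\end{equation}

\emph{Step 1: $s\geq\kappa_1D$ for some $\kappa_1=\kappa_1(b,c_0)>0$.} Choose $k$ with $\log(2kb+1)\leq c_0k/2$, and put $r=\lceil\log_2k\rceil$. Say that the $i$-th coordinate of $\tau$ is \emph{active at $\ell$} if $B_{A_i}(W_i)$ meets $[\ell-r,\ell]$. If $q_\ell$ is the probability of this event, then $\sum_\ell q_\ell\leq(r+1)s$. Let $J$ be the set of $\ell$ at which at least two coordinates are active. By independence, $\PP(\ell\in J)\leq k^2q_\ell^2$. The indicator of an event of probability $p$ has entropy at most $2\sqrt p$, so
$$H(J)\leq\sum_\ell2kq_\ell\leq2k(r+1)s .$$

Now fix the values of $\mathbf A$, $V$ and $J$, and let $F$ be the set of tuples in $A_1\times\dots\times A_k$ that give these values of $V$ and $J$. Let $\tau\neq\tau'$ lie in $F$, and put $\ell=\scl(\tau-\tau')$. We claim that some coordinate of $\tau$ is active at $\ell$. The coordinates of $\tau-\tau'$ sum to zero, so at least two of them have their scale in $[\ell-r,\ell]$. By \eqref{eq:maximal}, each of these two coordinates is active at $\ell$ in $\tau$ or in $\tau'$. If neither is active in $\tau$, then both are active in $\tau'$. In that case $\ell\in J$, and so $\tau$ too has active coordinates at $\ell$. This proves the claim.

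It follows that $N_F(\tau)\leq(r+1)\sum_i|B_{A_i}(W_i)|$. Lemma \ref{lem:kraft} gives $H(\tau\mid\mathbf A,V,J)\leq k^2(r+1)s\log4$. Altogether,
\begin{align*}
c_0kD\leq H(\tau\mid\mathbf A)&\leq H(V)+H(J)+H(\tau\mid\mathbf A,V,J)\\
&\leq\tfrac12c_0kD+(2k+k^2\log4)(r+1)s,
\end{align*}
which completes Step 1.

\emph{Step 2: small values of $m_\ell$ contribute little to $s$.} Let $k$ be arbitrary again. Let $\phi_\ell(y)$ be the conditional probability, given $\mathbf A$, that $|V-y|<2^\ell$. Consider the tuples with some coordinate in an $\ell$-pair. Replacing the first such coordinate by its partner is an involution of this set of tuples, and it preserves the conditional law of $\tau$. It exchanges sums $y,y'$ with $2^\ell\leq|y-y'|<2^{\ell+1}$. The open intervals of radius $2^{\ell-1}$ about $y$ and $y'$ are disjoint, and both lie within distance $2^{\ell+2}$ of either point. So $\phi_{\ell+2}\geq2\phi_{\ell-1}$ at one of $y,y'$ at least. Hence
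$$\E\log\frac{\phi_{\ell+2}(V)}{\phi_{\ell-1}(V)}\geq\frac{\log2}2\big(1-(1-m_\ell)^k\big).$$
The sum of the left-hand sides over $\ell\in\Z$ telescopes to $3H(V\mid\mathbf A)$. Also, $1-(1-m)^k\geq km/2$ for $0\le m\leq1/k$. By \eqref{eq:sumset},
$$\sum_{\ell:\,m_\ell\leq1/k}m_\ell\leq\frac{18\,D\log(2kb+1)}k .$$
Choose $k$ so that the right-hand side is at most $\kappa_1D/2$. By Step 1, and since $m_\ell\leq1$, we have $m_\ell>1/k$ for at least $\kappa_1D/2$ values of $\ell$. Take $\kappa=\min\{1/k,\kappa_1/2\}$.
\end{proof}

\subsection{A stationary process}
We turn to the setting of Theorem \ref{thm:series}. Replacing each $\varepsilon_n$ by $1-\varepsilon_n$ reflects $X$, so we may assume that $g$ is increasing. Let $X_n=\sum_{j\leq n}\varepsilon_ja_j\beta^{-j}$, and put
$$Z_n=T^ng(X),\qquad Y_n^k=T^{n-k}g(X_n)\quad(n>k\geq0).$$
We set all undefined terms, including those with index $n\leq0$, equal to $0$. Then
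$$\xi=\big(a_n,\varepsilon_n,Z_n,(Y_n^k)_{k\geq0}\big)_{n\in\Z}$$
is a point of a compact metrizable two-sided shift space.

Fix a typical realization of $(\varepsilon_n)$ for which $c=g'(X)\notin E_\beta$, and a limit measure $\nu$ of $g(X)$ with $\nu(\{0\})=0$. Along a subsequence of a sequence defining $\nu$, the measures $\frac1N\sum_{n\leq N}\delta_{\sigma^n\xi}$ converge to a shift-invariant measure $\PP$. From now on $a_n,\varepsilon_n,Z_n,Y_n^k$ denote the coordinates of the stationary process with law $\PP$, and $c>0$ is a constant. Each $Z_n$ has law $\nu$.

Let $\F_p$ be the $\sigma$-algebra generated by the whole sequence $a$, and by the $\varepsilon_n$ and $Y_n^k$ with $n\leq p$ and $k\geq0$. Put
$$R_p=c\sum_{j\geq1}\varepsilon_{p+j}a_{p+j}\beta^{-j},\qquad C=1+\frac c{\beta-1}.$$

\begin{Claim}\label{claim:process}
For all $p\in\Z$ and $k\geq0$, the following hold under $\PP$.
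\begin{enumerate}
\item Almost surely $a_n=1$ for infinitely many $n>0$, and $\beta^{m-n}\geq2$ whenever $m>n$ and $a_m=a_n=1$.
\item The variables $\varepsilon_n$, $n>p$, are uniform, independent, and independent of $\F_p$.
\item Almost surely on the event $\{Z_{p-k}>C\beta^{-k}\}$ we have $Z_{p-k}=Y_p^k+\beta^{-k}R_p$.
\item Almost surely $Z_{p+1}=TZ_p$.
\end{enumerate}
\end{Claim}

\begin{proof}
Part (1) follows from admissibility and stationarity.

For (2), let $\varphi$ be a continuous function of finitely many of the coordinates that generate $\F_0$. For the original random sequence $\xi$, the variable $\varphi(\sigma^n\xi)$ depends only on $\varepsilon_1,\dots,\varepsilon_n$. So the variables $\varphi(\sigma^n\xi)(\varepsilon_{n+1}-\frac12)$ are bounded martingale differences. Almost surely their averages tend to zero for all $\varphi$ in a countable dense family, and this is what we mean by a typical realization. Hence $\E(\varepsilon_1\mid\F_0)=\frac12$ under $\PP$, and (2) follows by stationarity.

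For (3), note that the original sequence satisfies, by the mean value theorem,
$$0\leq\beta^{n-k}\big(g(X)-g(X_n)\big)=(c+o(1))\,\beta^{-k}\sum_{j\geq1}\varepsilon_{n+j}a_{n+j}\beta^{-j}\qquad(n\to\infty).$$
For large $n$ this is at most $C\beta^{-k}$. By \eqref{eq:left}, it then equals $Z_{n-k}-Y_n^k$ whenever $Z_{n-k}>C\beta^{-k}$. So for each $\epsilon>0$ the orbit of $\xi$ eventually avoids the open set where $Z_{p-k}>C\beta^{-k}$ and $|Z_{p-k}-Y_p^k-\beta^{-k}R_p|>\epsilon$. This set is therefore $\PP$-null.

By (1) and (2), the conditional law of $R_p$ given $\F_p$ has no atoms. So (3), with $k$ large, shows that $\nu$ has no atoms in $(0,1]$. Since also $\nu(\{0\})=0$, the map $T$ is continuous $\nu$-almost everywhere, and (4) follows.
\end{proof}

Let $\nu_p$ be the conditional law of $Z_0$ given $\F_p$, and let $\nu_*$ be its conditional law given $\F_{-\infty}=\bigcap_p\F_p$. By the reverse martingale theorem, $\nu_p\to\nu_*$ weakly almost surely as $p\to-\infty$. The measure $\nu=\E\nu_*$ is $T$-invariant by Claim \ref{claim:process}(4). To prove Theorem \ref{thm:series}, it is therefore enough to show that $\nu_*$ is almost surely absolutely continuous.

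\subsection{The drift argument}
For $\rho,\rho'\in\mathcal P([0,1])$, let $d(\rho,\rho')$ be the supremum of $|\int f\,d\rho-\int f\,d\rho'|$ over all $1$-Lipschitz functions $f:\R\to[0,1]$. This metric induces the weak topology. For $\delta>0$ put
$$\Delta(\rho,\delta)=\sup_f\Big(\int f(y-\delta)\,d\rho(y)-\int f\,d\rho\Big)\geq0,$$
where $f$ ranges over the $1$-Lipschitz functions $\R\to[0,1]$ that vanish on $(-\infty,0]$. This is a continuous function of $(\rho,\delta)$.

\begin{Lemma}\label{lem:ac}
If $\rho(\{0\})=0$ and $\Delta(\rho,\delta)=0$ for arbitrarily small $\delta>0$, then $\rho$ is absolutely continuous.
\end{Lemma}

\begin{proof}
The set of $\delta$ with $\Delta(\rho,\delta)=0$ is closed in $(0,\infty)$ and stable under addition, so it is all of $(0,\infty)$. Hence $\rho(E)\leq\rho(E-\delta)$ for Borel sets $E\subseteq(r,1]$ and $0<\delta<r$. Integrating over $\delta$ shows that $r\rho(E)$ is at most the Lebesgue measure of $E$.
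\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:series}]
Let $G\in\F_{-\infty}$ be the event that $\nu_*$ is not absolutely continuous, and suppose that $\PP(G)>0$. We have $\nu_*\circ\sigma=T\nu_*$, and $T$ preserves absolute continuity. So $G^c\subseteq\sigma^{-1}G^c$, and $G$ is invariant up to a null set. Thus $\PP_G=\PP(\cdot\mid G)$ is stationary, and Claim \ref{claim:process} holds for it too. In particular $\PP_G(a_0=1)>0$. Let $\kappa$ be given by Lemma \ref{lem:pairs} for
$$c_0=\tfrac12\,\PP_G(a_0=1)\log2,\qquad b=\lceil\beta(1+C)\rceil .$$

Almost surely $\nu_*(\{0\})=0$. So by Lemma \ref{lem:ac}, on $G$ we have $\Delta(\nu_*,\delta)>0$ for all small $\delta$. By continuity in $\delta$, there are $r,\gamma>0$ such that
\begin{equation}\label{eq:defect}
\PP_G\big(\Delta(\nu_*,\delta)\geq\gamma\ \text{ for all }\delta\in[r/(2\beta),r]\big)\geq1-\kappa/2 .
\end{equation}
Fix $k$ so large that
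\begin{equation}\label{eq:theta}
\theta:=\nu([0,C\beta^{-k}])<\gamma\kappa\,\PP(G)/16 .
\end{equation}
Finally, let $n$ be a large integer.

\emph{Pairing the words.} For $p\in\Z$, let $\mathcal W$ be the set of words $w\in\{0,1\}^n$ with $w_j\leq a_{p+j}$ for all $j$. Given $\F_p$, the word $w^*=(\varepsilon_{p+j}a_{p+j})_{j=1}^n$ is uniform on $\mathcal W$. For $w\in\mathcal W$ put
$$U(w)=Y_p^k+c\beta^{-k}\sum_{j=1}^nw_j\beta^{-j}\in[0,1+C],\qquad W(w)=T^nU(w).$$
By \eqref{eq:digits}, the $\F_p$-measurable set
$$A=\{W(w)-\beta^nY_p^k:w\in\mathcal W\}$$
is contained in the set $\Lambda$ of Lemma \ref{lem:pairs} built from the $D=2n$ numbers $c\beta^{n-k-j}$ and $\beta^{n-j}$, $1\leq j\leq n$.

The map $W$ is injective. Indeed, if $W(w)=W(w')$, then $c\sum_j(w_j-w_j')\beta^{n-j}\in\Z[\beta]$. For $w\neq w'$ the sum is non-zero by Claim \ref{claim:process}(1), and this contradicts $c\notin E_\beta$. Hence $\log|A|=\log2\cdot\sum_{j=1}^na_{p+j}$, whose $\PP_G$-expectation is $c_0D$.

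The diameter of $A$ is less than $1$, so $A$ has $\ell$-pairs only for $\ell<0$. By Lemma \ref{lem:pairs} there is $\ell\leq-2\kappa n$ such that
\begin{equation}\label{eq:paired}
\PP_G\big(W(w^*)-\beta^nY_p^k\text{ belongs to an $\ell$-pair of }A\big)\geq\kappa .
\end{equation}
By stationarity, the same $\ell$ works for every $p$. On the event in \eqref{eq:paired}, let $w^{**}$ be the word corresponding to the other point of the pair. Off this event, put $w^{**}=w^*$. Then $w^{**}$ is also uniform on $\mathcal W$ given $\F_p$.

Let $h$ be the integer with $r/\beta<2^{\ell+1}\beta^h\leq r$. Then $h\to\infty$ as $n\to\infty$. We now fix
$$q=k-h,\qquad p=q-n .$$
On the event in \eqref{eq:paired} we have
\begin{equation}\label{eq:delta}
\delta:=\beta^h|W(w^*)-W(w^{**})|\in[r/(2\beta),r].
\end{equation}

\emph{Both words lead to nearly the same measure.} For $w\in\mathcal W$, let $\rho_w$ be the conditional law of $T^h(W(w)+\beta^{-k}R_q)$ given $\F_p$. Outside an event of $\PP$-probability at most $2\theta$, both $Z_{p-k}$ and $Z_{q-k}$ exceed $C\beta^{-k}$. In that case Claim \ref{claim:process}(3) gives $Z_{p-k}=U(w^*)+\beta^{-n}\beta^{-k}R_q$. Since $T^nZ_{p-k}=Z_{q-k}>\beta^{-k}R_q$, it follows from \eqref{eq:left} that $Z_{q-k}=W(w^*)+\beta^{-k}R_q$. As $q-k=-h$, we get
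$$Z_0=T^h\big(W(w^*)+\beta^{-k}R_q\big).$$
By Claim \ref{claim:process}(2), the conditional law of the right-hand side given $\F_q$ is $\rho_{w^*}$. So $\E\,d(\rho_{w^*},\nu_q)\leq2\theta$. The measure $\nu_*$ is $\F_p$-measurable, and $w^*,w^{**}$ have the same law given $\F_p$. Therefore
\begin{equation}\label{eq:close}
\E\,d(\rho_{w^{**}},\nu_*)=\E\,d(\rho_{w^*},\nu_*)\leq2\theta+\E\,d(\nu_q,\nu_*).
\end{equation}

\emph{The two measures differ by a translation.} Suppose that $W(w')=W(w)-\beta^{-h}\delta$ with $\delta>0$. By \eqref{eq:left},
$$T^h\big(W(w')+\beta^{-k}R_q\big)=T^h\big(W(w)+\beta^{-k}R_q\big)-\delta$$
whenever the right-hand side is non-negative. Hence $\int f(y-\delta)\,d\rho_w(y)\leq\int f\,d\rho_{w'}$ for each $f$ in the definition of $\Delta$. So on the event in \eqref{eq:paired}, with $\delta$ as in \eqref{eq:delta},
$$\Delta(\nu_*,\delta)\leq d(\rho_{w^*},\nu_*)+d(\rho_{w^{**}},\nu_*).$$
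By \eqref{eq:defect} and \eqref{eq:paired}, the right-hand side is at least $\gamma$ on an event of $\PP$-probability at least $\kappa\PP(G)/2$. With \eqref{eq:close} this gives
$$\gamma\kappa\,\PP(G)/2\leq4\theta+2\,\E\,d(\nu_q,\nu_*).$$
As $n\to\infty$ we have $q\to-\infty$, and the last term tends to zero. This contradicts \eqref{eq:theta}. Hence $\PP(G)=0$, and $\nu$ is the Parry measure.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:converse}}\label{sec:main}

We use the following result of Algom, Baker and Shmerkin \cite[Theorems 1.2 and 1.3, and Section 4]{ABS}. It holds for every $\beta>1$, since the Pisot assumption enters their paper only through the final appeal to \cite[Theorem 1.2]{HS}.

\begin{theorem}\label{thm:ABS}
Every non-atomic self-similar measure $\mu$ is the expectation of a random measure which almost surely generates a fixed non-trivial $S$-ergodic distribution $P$. If $s_i\not\sim\beta$ for some $i$, then $k/\log\beta\notin\Sigma(P,S)$ for every integer $k\neq0$.
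\end{theorem}

Let $\omega=(\omega_m)_{m\geq1}$ be independent letters with law $(p_i)$. Then $\mu$ is the law of
$$\Pi(\omega)=\lim_{m\to\infty}f_{\omega_1}\circ\dots\circ f_{\omega_m}(0).$$
Write $\omega|m=\omega_1\dots\omega_m$. For a word $v$, let $s_v$ be the product of the corresponding contraction ratios, with $s_\emptyset=1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $s_i\not\sim\beta$ for some $i$, then $g\mu$ is pointwise $\beta$-normal by Theorems \ref{thm:ABS} and \ref{thm:criterion}(2). So assume that $s_i\sim\beta$ for all $i$. By Theorems \ref{thm:ABS} and \ref{thm:criterion}(1), for $\mu$-almost every $x$ no limit measure of $g(x)$ has an atom at $0$.

Fix $i,j$ with $x_i\neq x_j$, and a word $v$ of length $0$ or $1$. The difference $f_i\circ f_j-f_j\circ f_i$ is the non-zero constant
$$d_{ij}=(1-s_i)(1-s_j)(x_i-x_j).$$
We will prove that for $\mu$-almost every $x$,
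\begin{equation}\label{eq:alternative}
g(x)\text{ is $\beta$-normal}\qquad\text{or}\qquad g'(x)\,d_{ij}\,s_v\in E_\beta .
\end{equation}
This implies the theorem. Indeed, suppose that $g'(x)d_{ij}s_v\in\Q(\beta)$ for all such $i,j,v$. Taking quotients shows that every contraction ratio lies in $\Q(\beta)$, which gives (a). Dividing by $(1-s_i)(1-s_j)$ then gives (b).

To prove \eqref{eq:alternative} we forget the order within pairs of letters, in the spirit of \cite{GSSY,ABS}. Let $L=\{|v|,|v|+2,|v|+4,\dots\}$. Call $m\in L$ a \emph{switch} if
$$\{\omega_{m+1},\omega_{m+2}\}=\{i,j\}\quad\text{and}\quad s_{\omega|m}=s_v\beta^{-n(m)}\ \text{ for some integer }n(m)\geq1 .$$
Go through the switches in increasing order, and retain $m$ if $\beta^{n(m)-n(m')}\geq2$ for all previously retained $m'$. Let $a$ be the indicator of the set $\{n(m):m\text{ is retained}\}$.

We check that $a$ is almost surely admissible. The contraction ratios have finite order in the multiplicative group $(\R\setminus\{0\})/\beta^\Z$. So the products of two of them generate, even as a semigroup, a finite subgroup $\Gamma$. The class of $s_{\omega|m}/s_v$ lies in $\Gamma$ for all $m\in L$. Choose a word $u$ in which every element of $\Gamma$ is the class of $s_{u'}$ for some prefix $u'$ of even length that is followed by $ij$. With finitely many exceptions, every occurrence of $u$ in $\omega$ starting just after a position in $L$ contains a switch. By the ergodic theorem, the upper density of the $m$ for which $[m,m+R]$ contains no switch almost surely tends to $0$ as $R\to\infty$. The increments of $-\log|s_{\omega|m}|$ are bounded above and below by positive constants, and each $n(m)$ is at bounded distance from a retained one. Hence \eqref{eq:gaps} holds, and $a$ is admissible.

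The retained switches are determined by the first $|v|$ letters of $\omega$ and the unordered pairs $\{\omega_{m+1},\omega_{m+2}\}$, $m\in L$. Condition on these data, and on the order of every pair that is not at a retained switch. The remaining orders are independent and uniform. Changing $ji$ to $ij$ at a retained switch $m$ adds $d_{ij}s_{\omega|m}$ to $\Pi(\omega)$. Therefore, conditionally,
$$\Pi(\omega)=y+d_{ij}s_vX,\qquad X=\sum_{n\geq1}\varepsilon_na_n\beta^{-n},$$
with $y$ constant and the $\varepsilon_n$ independent and uniform on $\{0,1\}$. Apply Theorem \ref{thm:series} to the diffeomorphism $X\mapsto g(y+d_{ij}s_vX)$, whose derivative is $g'(\Pi(\omega))d_{ij}s_v$. Since limit measures almost surely have no atom at $0$, this yields \eqref{eq:alternative}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Fix $i_0\in\mathcal A$ and take $y=-cx_{i_0}$. After conjugating the IFS by $x\mapsto cx+y$, we may assume that $c=1$, $y=0$, and all $s_i,t_i$ lie in $\Q(\beta)$. Choose positive integers $q$ and $e_i$ with $s_i^q=\beta^{-e_i}$. Let $x=\Pi(\omega)$, put $r_m=e_{\omega_1}+\dots+e_{\omega_m}$, and let $m(n)$ be the largest $m\ge 0$ with $r_m\leq qn$. By \eqref{eq:digits},
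$$T^nx=u_n+\lambda_n\Pi(\sigma^{m(n)}\omega),$$
where
$$\lambda_n=\beta^ns_{\omega|m(n)},\qquad u_n=\sum_{0\leq m<m(n)}\beta^ns_{\omega|m}\,t_{\omega_{m+1}}-\sum_{j=1}^nz_j(x)\beta^{n-j}.$$

We have $(\beta^ns_{\omega|m})^q=\beta^{qn-r_m}$. So $\lambda_n$ takes finitely many values, and consequently $u_n$ is bounded. The same identity shows that, for $m\leq m(n)$, the number $\beta^ns_{\omega|m}$ is an algebraic integer of $\Q(\beta)$. Its image under a non-identity embedding $\iota$ of this field has modulus $|\iota\beta|^{(qn-r_m)/q}$. Since $|\iota\beta|<1$ and the $r_m$ are distinct, the other conjugates of $u_n$ are bounded as well. The $u_n$ have a common denominator, so they too take finitely many values.

Now $m(n)\leq qn$, and $m(n)$ takes each value a bounded number of times. By the ergodic theorem, for almost every $\omega$ the points $\Pi(\sigma^m\omega)$ equidistribute for $\mu$. Then every limit measure of $x$ is at most a constant times a finite sum of affine images of $\mu$. It is therefore singular, and $x$ is not $\beta$-normal.
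\end{proof}

\begin{Remark}\label{rem:examples}
Let $\beta>1$, let $M$ be a large integer, and let $X=\sum_{n\geq1}\varepsilon_n\beta^{-Mn}$. The law of $X$ is a singular self-similar measure, which satisfies (a) and has its fixed points in $\Q(\beta)$. The series is the $\beta$-expansion of $X$. So the orbit of $X$ stays in a compact set of Lebesgue measure zero, and $X$ is never $\beta$-normal. Thus the exceptional case of Theorem \ref{thm:main} contains non-normal measures in every base.

If $\beta$ is transcendental, then $\frac12\notin E_\beta$. By \eqref{eq:alternative}, applied with $v=\emptyset$ and $d_{ij}=\beta^{-M}(1-\beta^{-M})$, or directly by Theorems \ref{thm:ABS}, \ref{thm:criterion}(1) and \ref{thm:series}, the number $X/2+y$ is almost surely $\beta$-normal for every $y\in\R$. So Theorem \ref{thm:converse} does not extend to transcendental bases.
\end{Remark}

\begin{thebibliography}{99}

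\bibitem{Algom} A. Algom, \emph{Recent progress on pointwise normality of self-similar measures}, arXiv:2504.18192.

\bibitem{ABS} A. Algom, S. Baker and P. Shmerkin, \emph{On normal numbers and self-similar measures}, Adv. Math. 399 (2022), 108276.

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Pointwise normality and Fourier decay for self-conformal measures}, Adv. Math. 393 (2021), 108096.

\bibitem{BKPW} B. B\'ar\'any, A. K\"aenm\"aki, A. Py\"or\"al\"a and M. Wu, \emph{Scaling limits of self-conformal measures}, arXiv:2308.11399.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011), 1111--1162.

\bibitem{Cassels} J. W. S. Cassels, \emph{On a problem of Steinhaus about normal numbers}, Colloq. Math. 7 (1959), 95--101.

\bibitem{DGW} Y. Dayan, A. Ganguly and B. Weiss, \emph{Random walks on tori and normal numbers in self-similar sets}, arXiv:2002.00455.

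\bibitem{Fishbein} N. Fishbein, \emph{Some measure rigidity and equidistribution results for $\beta$-maps}, arXiv:2303.10609.

\bibitem{GSSY} D. Galicer, S. Saglietti, P. Shmerkin and A. Yavicoli, \emph{$L^q$ dimensions and projections of random measures}, Nonlinearity 29 (2016), 2609--2640.

\bibitem{Hochman} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal measures}, Invent. Math. 202 (2015), 427--479.

\bibitem{Hofbauer} F. Hofbauer, \emph{$\beta$-shifts have unique maximal measure}, Monatsh. Math. 85 (1978), 189--198.

\bibitem{Host} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. 91 (1995), 419--428.

\bibitem{KK} S. Kittle and C. Kogler, \emph{The exact overlaps conjecture for self-similar measures on the real line}, arXiv:2610.10511.

\bibitem{OpenAI} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint (2026), github.com/openai/math.

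\bibitem{Parry} W. Parry, \emph{On the $\beta$-expansions of real numbers}, Acta Math. Acad. Sci. Hungar. 11 (1960), 401--416.

\bibitem{Renyi} A. R\'enyi, \emph{Representations for real numbers and their ergodic properties}, Acta Math. Acad. Sci. Hungar. 8 (1957), 477--493.

\bibitem{Schmidt} W. M. Schmidt, \emph{On normal numbers}, Pacific J. Math. 10 (1960), 661--672.

\bibitem{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019), 707--751.

\end{thebibliography}

\end{document}
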